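\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{quest}{Question}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\newcommand{\flt}{\mathrm{Flt}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fltR}{\flt^{\R}_d}
\newcommand{\width}{\mathrm{width}}

\begin{document}

\title{The order of all generalized flatness constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The generalized flatness constant of a convex body $X\subseteq\R^d$ is the lattice width beyond which every convex body contains a unimodular copy of $X$. We determine it, with real translations allowed, for every $X$ up to a factor $d^{o(1)}$ that is uniform in $X$: it is $d$ times the covering radius of the polar body of $X-X$. For lattice polytopes the same holds with integral translations. The order is $d^{1+o(1)}$ for the standard simplex and crosspolytope, and $d^{2+o(1)}$ for the unit cube. The main step is to construct an isomorphism between any two stable lattices that is almost as small as a Gaussian matrix.
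\end{abstract}

\maketitle

\section{Summary}

Averkov, Hofscheier and Nill \cite{AHN} introduced generalized flatness constants and asked for their order, starting with simplices and crosspolytopes. We treat all convex bodies at once. Our results are:

\begin{enumerate}
\item Lower and upper bounds for the generalized flatness constant of an arbitrary convex body, which match up to a factor $d^{o(1)}$ (Theorem~\ref{thm:main} and Corollary~\ref{cor:cover}).
\item The exponent of $d$ in Questions~6 and~7 of \cite{AHN}, and a formula for all unconditional bodies (Corollary~\ref{cor:examples}).
\item A criterion for one body to contain a unimodular copy of another, in terms of a product of two covering radii (Theorem~\ref{thm:two}).
\item Isomorphisms of small norm between arbitrary stable lattices (Theorem~\ref{thm:iso}).
\end{enumerate}

We do not remove the factor $d^{o(1)}$, see Question~\ref{q:loss}.

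\subsection*{Organization of the paper}
Section~\ref{sec:main} presents the results on convex bodies, and Section~\ref{sec:lattices} the results and tools on Euclidean lattices. Section~\ref{sec:proofmain} deduces Theorems~\ref{thm:main} and~\ref{thm:two} from Theorem~\ref{thm:iso}, which is proved in Section~\ref{sec:proofiso}. Throughout, $c$ and $C$ are positive absolute constants that may change from line to line.

\section{The main results from the viewpoint of convex bodies}
\label{sec:main}

\subsection{The order of generalized flatness constants}

Convex bodies are assumed to have non-empty interior. For a linear functional $u$ we write $\width_u(K)=\max_K u-\min_K u$, and $\width(K)$ is the minimum of these numbers over $u\in(\Z^d)^*\setminus\{0\}$. An \emph{$\R$-unimodular copy} of $X$ is a set $AX+b$ with $A\in\GL(d,\Z)$ and $b\in\R^d$. It is a \emph{unimodular copy} if $b\in\Z^d$. Following \cite{AHN}, let $\fltR(X)$, respectively $\flt_d(X)$, be the supremum of $\width(K)$ over the convex bodies $K\subseteq\R^d$ that contain no $\R$-unimodular, respectively no unimodular, copy of $X$.

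The classical flatness constant is $\flt(d)=\flt_d(\{0\})$. After work of Reis and Rothvoss \cite{ReRo} and others, Wang and Xue \cite{WX} proved $\flt(d)\le 2d$, which is asymptotically sharp by \cite{MSW}. With this bound, \cite[Theorem~2.1]{AHN} gives $\flt_d(\Delta_d)=O(d^2)$ for the standard simplex $\Delta_d$. Other bodies are treated in \cite{AHN} by enclosing them in a dilate of $\Delta_d$, which gives $O(d^3)$ for the crosspolytope and the cube. Exact values for $\Delta_2$ were found in \cite{CHH}.

The following parameter turns out to govern the problem.

\begin{defn}
For a convex body $X\subseteq\R^d$ let
\[
\kappa(X)\coloneqq\max_V\; k\cdot\vol_V\bigl((X-X)\cap V\bigr)^{1/k}.
\]
Here $V$ ranges over the non-zero rational subspaces, $k=\dim V$, and $\vol_V$ is normalized so that $V\cap\Z^d$ has covolume one.
\end{defn}

\begin{thm}
\label{thm:main}
Let $X\subseteq\R^d$ be a convex body and $d\ge2$.
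\begin{enumerate}
\item We have $\fltR(X)\ge c\,d\,\kappa(X)$.
\item For every $\varepsilon>0$ there is $d_0(\varepsilon)$, independent of $X$, such that $\fltR(X)\le d^{1+\varepsilon}\kappa(X)$ if $d\ge d_0(\varepsilon)$.
\end{enumerate}
\end{thm}

The proof is given in Section~\ref{sec:proofmain}. The answer can also be written without subspaces. Let $\mu(K)$ be the covering radius of $K$, and let
\[
\mu^*(X)\coloneqq\max_{t\in(\R^d)^*}\;\min_{u\in(\Z^d)^*}\width_{t-u}(X)
\]
be the covering radius of $(X-X)^\circ$ with respect to the dual lattice.

\begin{cor}
\label{cor:cover}
Uniformly over all convex bodies $X\subseteq\R^d$,
\[
\fltR(X)=d^{1+o(1)}\,\mu^*(X).
\]
If $X$ is a lattice polytope, the same holds for $\flt_d(X)$.
\end{cor}
\begin{proof}
The polar of $(X-X)\cap V$ is a lattice projection of $(X-X)^\circ$, so its normalized volume $v^\circ$ is at least $\mu^*(X)^{-k}$. Conversely, $\mu^*(X)\le C\log d\cdot\max_V(v^\circ)^{-1/k}$ by \cite[Theorem~1.1]{WX}. The Blaschke--Santal\'o and Bourgain--Milman inequalities therefore give
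\begin{equation}
\label{eq:kappamu}
c\,\kappa(X)\le\mu^*(X)\le C\,\kappa(X)\log d .
\end{equation}
This proves the first claim. Next, if $AX+b\subseteq\lambda K$ with $0<\lambda<1$ and $z$ is a lattice point of $(1-\lambda)K+b$, then $AX+z\subseteq K$. Hence $\fltR(X)\le\flt_d(X)\le\fltR(X)+\flt(d)$. Since $\flt(d)\le2d$ and lattice polytopes have $\kappa(X)\ge2$, the second claim follows.
\end{proof}

\subsection{Simplices, crosspolytopes and cubes}

Let $\Diamond_d$ be the standard crosspolytope. A body is \emph{unconditional} if it is invariant under sign changes of the coordinates.

\begin{cor}
\label{cor:examples}
If $X$ is unconditional, then $\fltR(X)=d^{1+o(1)}\max_{x\in X}\|x\|_1$. Moreover, uniformly over positive integers $n$,
\[
\flt_d(n\Delta_d)=n\,d^{1+o(1)},\qquad \flt_d(n\Diamond_d)=n\,d^{1+o(1)},\qquad \flt_d([0,n]^d)=n\,d^{2+o(1)},
\]
and likewise for $\fltR$.
\end{cor}
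\begin{proof}
For unconditional $X$ the maximum defining $\mu^*(X)$ is attained at $t=(\frac12,\dots,\frac12)$, so $\mu^*(X)=\max_X\|x\|_1$. This covers the crosspolytope and, after a translation, the cube. For the simplex use $\frac12\le\mu^*(\Delta_d)\le\mu^*(\Diamond_d)=1$.
\end{proof}

\begin{rem}
For the unit ball of $\ell_p^d$ the order is $d^{2-1/p+o(1)}$. Taking $V=\R^d$ in Theorem~\ref{thm:main}(1) shows that every body of volume one has $\fltR(X)\ge c\,d^2$.
\end{rem}

\subsection{A criterion in terms of two covering radii}

For centrally symmetric $K$, the hypothesis on the width can be replaced by one on the covering radius.

\begin{thm}
\label{thm:two}
Let $\varepsilon>0$ and $d\ge d_0(\varepsilon)$. Let $X,K\subseteq\R^d$ be convex bodies with $K=-K$. If $\mu(K)\,\mu^*(X)\le d^{-\varepsilon}$, then $K$ contains an $\R$-unimodular copy of $X$.
\end{thm}

\begin{quest}
\label{q:loss}
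Can the factor $d^{o(1)}$ in Corollary~\ref{cor:cover} be replaced by a power of $\log d$, or by a constant?
\end{quest}

\section{The relation to Euclidean lattices}
\label{sec:lattices}

\subsection{Background and notation}

From now on a lattice $\Lambda$ comes with a Euclidean norm $|\cdot|$ on its real span. Sublattices, duals, tensor products and quotients by primitive sublattices carry the induced norms. We write $\lambda_i$ for the successive minima. Minkowski's theorem gives $\lambda_1\le\sqrt r\,\det^{1/r}$ in rank $r$.

We call $\Lambda$ \emph{$\sigma$-sparse} if $\det Z\ge\sigma^{\rk Z}$ for all sublattices $Z$. We call it \emph{$\sigma$-dense} if $\Lambda^*$ is $\sigma^{-1}$-sparse, that is, if every quotient of rank $r$ has determinant at most $\sigma^r$. It is \emph{$\sigma$-stable} if it is both. The prefix is omitted for $\sigma=1$. The following facts are standard \cite{Gra,RSD}.

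\begin{itemize}
\item[(S1)] Let $\Lambda'\subseteq\Lambda$ be primitive. For a sublattice $Z$ with image $\bar Z$ in $\Lambda/\Lambda'$ we have $\det Z\ge\det(Z\cap\Lambda')\det\bar Z$. So if $\Lambda'$ and $\Lambda/\Lambda'$ are both $\sigma$-sparse, or both $\sigma$-dense, then so is $\Lambda$. The image of a $\sigma$-dense lattice under a homomorphism of lattices of operator norm at most $K$ is $K\sigma$-dense.
\item[(S2)] Every lattice has a \emph{canonical filtration} by primitive sublattices whose successive quotients are $\sigma_i$-stable with $\sigma_1<\sigma_2<\cdots$. The last member with $\sigma_i\le\sigma$, denoted $\Lambda_{\le\sigma}$, is $\sigma$-dense and contains every $\sigma$-dense sublattice. It is invariant under all isometries of $\Lambda$.
\item[(S3)] The quotients in (S2) can be rescaled independently, by rescaling the norm on the orthogonal complement of each member in the next. In particular, a dense lattice becomes stable after enlarging its norm.
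\end{itemize}

The letter $g$ denotes a standard Gaussian vector, and $\E\|g\|$ is the \emph{Gaussian mean} of a seminorm $\|\cdot\|$. It does not increase when we pass to a subspace or enlarge the Euclidean norm, and $\|x\|\le2|x|\,\E\|g\|$. Put $\rho_s(\Lambda)=\sum_{y\in\Lambda}e^{-\pi|y|^2/s^2}$. The \emph{discrete Gaussian} $D_{\Lambda,s}$ is the probability distribution on $\Lambda$ proportional to these summands.

Except in Section~\ref{sec:proofmain}, $d$ is large and $\ell\coloneqq(\log d)^2$. The next lemma is a known consequence of the reverse Minkowski theorem of Regev and Stephens-Davidowitz and of Banaszczyk's methods \cite{Ban93,Ban96}.

\begin{lem}
\label{lem:gauss}
Let $\Lambda$ have rank $n\le d^2$, and let $\|\cdot\|$ be a seminorm.
\begin{enumerate}
\item If $\Lambda$ is sparse, it has at most $(C\ell\max\{1,\lambda/\sqrt n\})^n$ vectors of length at most $\lambda$.
\item Always $\rho_s(\Lambda)\ge s^n/\det\Lambda$. If $\Lambda$ is $\sigma$-dense and $s\ge\ell\sigma$, then $\rho_s(\Lambda)\le2s^n/\det\Lambda$.
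\item If $y$ has distribution $D_{\Lambda,s}$, then $\E\|y\|\le Cs\,\E\|g\|$.
\item If $\Lambda$ is $\sigma$-dense, every translate of $\Lambda$ within its span contains a point $y$ with $\|y\|\le C\ell\sigma\,\E\|g\|$. In particular, $\lambda_n(\Lambda)\le C\ell\sigma\sqrt n$.
\end{enumerate}
\end{lem}
\begin{proof}
By \cite{RSD}, a sparse lattice of rank $n$ has $\rho_{1/t}\le\frac32$ for $t=10(\log n+2)$. As $\ell\ge2t$, it has $\rho_{1/\ell}\le1+2^{-4}$. Now (1) follows from $\rho_s\le(s\ell)^n\rho_{1/\ell}$ \cite{Ban93} with $s=\max\{1,\lambda/\sqrt n\}$.

Poisson summation gives (2), and shows that $\rho_s(\Lambda+x)\le\rho_s(\Lambda)$. It also shows that $\rho_s(\Lambda+x)$ varies with $x$ by a factor of at most $2$ when $\Lambda$ is $\sigma$-dense and $s=\ell\sigma$. Hence the discrete Gaussian on $\Lambda$, and in the latter case also on any translate, satisfies $\E e^{\langle y,v\rangle}\le2e^{s^2|v|^2}$ for all $v$. Talagrand's comparison theorem \cite[Section~8.6]{Ver} states that such a vector has $\E\|y\|\le Cs\,\E\|g\|$. This proves (3) and (4), as $\lambda_n$ is at most twice the Euclidean covering radius.
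\end{proof}

\subsection{Isomorphisms of small norm}

We view a tensor in $L\otimes\Lambda$ as a homomorphism $L^*\to\Lambda$. Given norms on the spans of $L$ and $\Lambda$, let $\|\cdot\|_\otimes$ be the operator norm from the dual of the first norm to the second.

\begin{thm}
\label{thm:iso}
Let $\varepsilon>0$ and $d\ge d_0(\varepsilon)$. Let $L$ and $\Lambda$ be dense lattices of rank $d$, equipped with norms of Gaussian mean at most one. Then there is an isomorphism $L^*\to\Lambda$ with $\|\cdot\|_\otimes\le d^{\varepsilon}$.
\end{thm}

For comparison, Chevet's inequality \cite[Section~8.7]{Ver} bounds the Gaussian mean of $\|\cdot\|_\otimes$ by $C$ times the product of the two Gaussian means. A Gaussian matrix, however, has determinant about $d^{d/2}$, and we need determinant $\pm1$.

\subsection{Tensor products}

The next statement is the case over $\Z$ of a conjecture of Bost, see \cite{BC,GR} for partial results. We use it as a tool and include a proof because we know no published reference. The proof borrows the reduction to a balanced subspace from Ramanan and Ramanathan \cite{RaRa}, the use of symmetries of the canonical filtration from Bost, and the dimension count in tensor powers from spectrum estimation \cite{KW}.

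\begin{prop}
\label{prop:tensor}
The tensor product of two sparse lattices is sparse. Dually, the tensor product of two dense lattices is dense.
\end{prop}

\begin{lem}
\label{lem:conc}
Let $G$ have rank $n$ and determinant $\delta^n$, and let $\eta>0$. There is $\tau>0$ such that for large $m$, both the rank of $(G^{\otimes m})_{\le(\delta e^{-\eta})^m}$ and the corank of $(G^{\otimes m})_{\le(\delta e^{\eta})^m}$ are at most $e^{-\tau m}n^m$.
\end{lem}
\begin{proof}
The second claim follows from the first for $G^*$, and we may assume $\delta=1$. Fix a basis of $G$. Let $K>1$ bound the operator norms of the resulting map $\Z^n\to G$ and of all matrix units. Then $G^{\otimes m}$ is $K^m$-dense. Define $\gamma$ by $K^\gamma=e^{\eta/2}$, and put $\tau=\gamma^2/2$. Let
\[
D=(G^{\otimes m})_{\le e^{-\eta m}},\qquad D'=(G^{\otimes m})_{\le e^{-\eta m/2}}.
\]
By (S1) and (S2), an operator that acts by matrix units on at most $\gamma m$ factors, and as the identity on the others, maps $D$ into $D'$.

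Index the basis of $G^{\otimes m}$ by words in $\{1,\dots,n\}^m$, ordered lexicographically. The rank of a sublattice is the number of leading words of its elements. A suitable operator of the above kind changes the leading word of a given vector in any prescribed way in up to $\gamma m$ positions. So the leading words of $D'$ include all words within Hamming distance $\gamma m$ of a leading word of $D$.

If $\rk D>e^{-\tau m}n^m$, the bounded differences inequality shows that these words make up a proportion $1-o(1)$ of all words. Then
\[
1=\det D'\cdot\det(G^{\otimes m}/D')\le e^{-\eta m\rk D'/2}\,K^{m(n^m-\rk D')}<1,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tensor}]
By (S1) and (S2) it suffices to treat stable lattices $E$ and $F$. We use induction on the sum of their ranks $a$ and $b$. Suppose that some sublattice $S\subseteq E\otimes F$ of rank $k$ has determinant less than one. Stable lattices form a compact set, so we may choose $E,F,S$ of the given ranks to minimize $\det S$. Write $\det S=e^{-2\eta k}$.

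If $E$ had a non-zero proper sublattice of determinant one, then this sublattice and the quotient would be stable. By induction and (S1), $E\otimes F$ would be sparse. Hence all small volume-preserving deformations of $E$ are stable. Let $P_S$ be the orthogonal projection onto the span of $S$. By minimality, $\tr((H\otimes1)P_S)=0$ for every traceless symmetric $H$. Thus the partial trace of $P_S$ over $F$ is $\frac ka$ times the identity. Likewise, its partial trace over $E$ is $\frac kb$ times the identity.

Let $D=((E\otimes F)^{\otimes m})_{\le e^{-\eta m}}$. By Lemma~\ref{lem:conc}, $D$ has rank at most $e^{-\tau m}(ab)^m$. By the same lemma for $S$ and by (S2), it contains a sublattice of $S^{\otimes m}$ of rank $(1-o(1))k^m$. So
\[
\tr(P_DP_S^{\otimes m})\ge(1-o(1))k^m.
\]

The group $\mathfrak S_m\times\mathfrak S_m$ permutes the factors $E$ and the factors $F$ separately, and it preserves $D$. Let $E_0\subseteq E_\R^{\otimes m}$ be the sum of all irreducible $\mathfrak S_m$-submodules of dimension at most $e^{-\tau m/2}a^m$, and define $F_0$ analogously. By Schur--Weyl duality, the number of summands in a decomposition of $E_\R^{\otimes m}$ into irreducibles is polynomial in $m$. Hence $\dim E_0=o(a^m)$ and $\dim F_0=o(b^m)$.

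Every irreducible constituent of $D_\R$ is a tensor product of two irreducible $\mathfrak S_m$-modules. By the bound on $\rk D$, at least one of the two is small in the above sense. Therefore $P_D\le P_{E_0}\otimes1+1\otimes P_{F_0}$, and
\[
\tr(P_DP_S^{\otimes m})\le(k/a)^m\dim E_0+(k/b)^m\dim F_0=o(k^m),
\]
a contradiction.
\end{proof}

We record a consequence for random tensors. It separates generic from arithmetically structured vectors, in the spirit of Rudelson and Vershynin \cite{RV}.

\begin{lem}
\label{lem:smallball}
Let $G,H$ be stable lattices of rank at most $d$, and let $\theta\coloneqq\ell/s<1$. Let $A\colon H^*\to G$ have distribution $D_{H\otimes G,s}$. For a prime $p$ and $x\in H^*\setminus pH^*$,
\[
\PP(Ax\in pG)\le2\max\Bigl\{\frac1p,\ \max_Y\frac{\theta^{\rk Y}}{\det Y}\Bigr\}^{\rk G},
\]
where $Y$ ranges over the primitive sublattices of $H^*$ with $x\in Y+pH^*$. For primitive $x$ we have $\PP(Ax=0)\le2\max_Y(\theta^{\rk Y}/\det Y)^{\rk G}$, where now $x\in Y$ and $\det Y\le|x|$.
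\end{lem}
\begin{proof}
Let $H'\subseteq H$ be the sublattice of index $p$ dual to $H^*+\Z x/p$. The first event is $A\in H'\otimes G$. Let $Z=(H'^*)_{\le\theta}$ and $r=\rk Z$. By (S3) we can shrink the norm of $H'$ so that it becomes $\theta^{-1}$-dense, while its determinant is multiplied by $\det Z/\theta^r$. This can only increase $\rho_s(H'\otimes G)$. Proposition~\ref{prop:tensor} and Lemma~\ref{lem:gauss}(2) now give
\[
\frac{\rho_s(H'\otimes G)}{\rho_s(H\otimes G)}\le2\Bigl(\frac{\theta^r}{p\det Z}\Bigr)^{\rk G}.
\]
If $Z=0$ we are done. Otherwise $Z\not\subseteq H^*$, because $H^*$ is sparse. Then $Y=Z\cap H^*$ is one of the admissible sublattices, and $\det Y=p\det Z$.

For the last claim let $p\to\infty$. Sublattices with $\det Y>|x|$ contribute less than $Y=\Z x$. There are finitely many others, and for these $x\in Y+pH^*$ implies $x\in Y$ once $p$ is large.
\end{proof}

\subsection{Counting sublattices}

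\begin{lem}
\label{lem:count}
Let $G$ be sparse of rank $n\in[d/2,d]$, and let $1\le r\le n$.
\begin{enumerate}
\item For $1\le D\le e^{d^2}$, at most $\ell^{Crd}\max\{1,D/\sqrt d\}^n$ primitive sublattices of rank $r$ have determinant at most $D$.
\item At most $d^{Cr^2}\ell^{Crd}$ sublattices of rank $r$ are $\sigma$-stable for some $\sigma\le\sqrt d$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For such a sublattice $Y$, list the numbers in (S2) with multiplicities given by the ranks, as $1\le\sigma_1\le\dots\le\sigma_r$. Their product is $\det Y$. Lemma~\ref{lem:gauss}(4), applied to the members of the filtration, gives $\lambda_i(Y)\le C\ell\sigma_i\sqrt r$. Round the $\sigma_i$ up to powers of two, which leaves at most $d^{3r}$ possibilities. As $Y$ is determined by any $r$ independent vectors in it, Lemma~\ref{lem:gauss}(1) bounds the number of $Y$ for each possibility by
\[
\prod_{i=1}^r\bigl(C\ell\max\{1,C\ell\sigma_i\sqrt{r/n}\}\bigr)^n\le\ell^{Crd}\max\{1,D\sqrt{r/n}\}^n .
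\]
It remains to note that $r^{n/2}\le2^{rd}$.

(2) Such a sublattice $Z$ has $\lambda_r(Z)\le d^2$ by Lemma~\ref{lem:gauss}(4). Take a size-reduced basis adapted to a flag of successive minima. In a suitable orthonormal frame it is an upper triangular matrix $B$, with entries of absolute value at most $d^2$. Its diagonal entries $b_j>0$ have product at least one.

Let $t_j$ be the power of two in $(b_j/8r,\,b_j/4r]$. Choosing the entries $H_{ij}$ in the order of increasing $j$, we find an upper triangular $H$ with $|H_{ij}|\le1/4r$ such that column $j$ of $B'=(I+H)B$ lies in $t_j\Z^r$. There are at most $d^{2r}$ choices for the $t_j$. For each of them there are at most $\prod_j(40rd^2/b_j)^r\le d^{Cr^2}$ choices for $B'$.

The lattice $Y=B'\Z^r$ is $2\sqrt d$-dense, and $Z$ is the image of a homomorphism $Y\to G$ of operator norm at most $2$. This homomorphism is a vector of length at most $2\sqrt r$ in $Y^*\otimes G$, which is $(2\sqrt d)^{-1}$-sparse by Proposition~\ref{prop:tensor}. By Lemma~\ref{lem:gauss}(1) there are at most $(C\ell)^{rn}$ such vectors.
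\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:two}}
\label{sec:proofmain}

The lower bound comes from a cube in a random lattice. For the upper bound we choose Euclidean structures adapted to $X$ and to $K$, and apply Theorem~\ref{thm:iso}. Put $B=X-X$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
There is a rational subspace $V$ of dimension $1\le k\le d-1$ such that $v=\vol_V(B\cap V)$ satisfies $kv^{1/k}\ge c\,\kappa(X)$. Indeed, suppose that $\kappa(X)$ is attained at $\R^d$. Minkowski's theorem for $B^\circ$ and the Bourgain--Milman inequality give a primitive $u$ with $\width_u(B)\le Cd\vol(B)^{1/d}$. By Brunn's theorem, $V=u^\perp$ has $v\ge\vol(B)/\width_u(B)$, which suffices.

Put $t=kv^{1/k}/(4\pi e)$, and let $\Lambda\subseteq\R^d$ be a Haar-random lattice of determinant one. By the mean value theorem of Siegel and Rogers \cite{Rog}, for $k<d$ the expected number of linearly independent $k$-tuples of $\Lambda$ in a Borel subset of $(\R^d)^k$ is the volume of that subset.

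Such tuples correspond to injective homomorphisms $\varphi\colon V\cap\Z^d\to\Lambda$. We have $\varphi(B\cap V)\subseteq[-t,t]^d$ exactly if all $d$ coordinates of $\varphi$ lie in $t(B\cap V)^\circ$. By the Blaschke--Santal\'o inequality, this body has volume at most $t^k(2\pi e/k)^k/v=2^{-k}$. So the expected number of such $\varphi$ is at most $2^{-kd}\le\frac14$. The expected number of non-zero $u\in\Lambda^*$ with $\|u\|_1\le d/4e$ is at most $2^{-d}\le\frac14$.

Choose $\Lambda$ for which both numbers vanish, and identify it with $\Z^d$. Then $[0,t]^d$ has lattice width at least $td/4e$ and contains no $\R$-unimodular copy of $X$.
\end{proof}

We will use the following observation twice. If a norm on an $r$-dimensional Euclidean space has Gaussian mean at most $m$, then its ball of radius $2m$ has Gaussian measure at least $\frac12$. Therefore
\begin{equation}
\label{eq:vol}
\vol\{x\colon\|x\|\le1\}\ge(2m)^{-r}.
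\end{equation}
The next proof follows the halving strategy of \cite{ReRo}.

\begin{lem}
\label{lem:X}
There is a Euclidean structure on $\R^d$ for which $\Z^d$ is sparse and $\E\,\width_g(X)\le C\kappa(X)(\log d)^3$.
\end{lem}
\begin{proof}
Let $\kappa=\kappa(X)$, and let $V$ be a rational subspace of dimension $k$. By the theorem of Figiel, Tomczak-Jaegermann and Pisier \cite[Chapters~2 and~3]{Pis}, $V$ has a Euclidean structure $q_V$ with
\[
\E\|g\|_{B\cap V}=\frac k{8\kappa},\qquad \E\,h_{B\cap V}(g)\le C\kappa\log d ,
\]
where $h$ denotes the support function. Let $V'\subseteq V$ be rational of dimension $r\ge k/2$. By \eqref{eq:vol}, $B\cap V'$ has $q_V$-volume at least $(2\kappa/r)^r$, while its normalized volume is at most $(\kappa/r)^r$. So $\det(V'\cap\Z^d)>1$. It follows that $(V\cap\Z^d)_{\le1}$ spans a subspace $V^-$ of dimension less than $k/2$. The quotient lattice in $V/V^-$ is sparse for $q_V$.

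Extend the functional $g$ measurably from $V$ to $\R^d$ by the Hahn--Banach theorem, and take the part of the extension that is linear in $g$. By Pisier's $K$-convexity inequality \cite[Theorem~2.5]{Pis}, this gives a Gaussian functional $g_V$ on $\R^d$ that restricts to $g$ and satisfies $\E\,h_B(g_V)\le C\kappa(\log d)^2$.

Start with $V_0=\R^d$ and put $V_{i+1}=V_i^-$. We reach $0$ after at most $C\log d$ steps. The sum of independent copies of the $g_{V_i}$ is the standard Gaussian functional of a Euclidean structure that dominates $q_{V_i}$ on each $V_i$. By (S1), it has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Let $K$ have lattice width $w$. We use the $MM^*$-estimate for arbitrary convex bodies, due to Bizeul and Klartag \cite{BK} together with E.~Milman \cite{Mil}. After a translation, it provides a Euclidean structure with
\[
\E\|g\|_{K\cap-K}\cdot\E\,\width_g(K)\le Cd(\log d)^C .
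\]
Scale it so that $\E\,\width_g(K)=w/4$. For a sublattice $Z\subseteq(\Z^d)^*$ of rank $r$, the set $\{u\in Z_\R\colon\width_u(K)<w\}$ contains no non-zero point of $Z$. By \eqref{eq:vol} its volume is at least $2^r$. So $\det Z\ge1$ by Minkowski's theorem, and $\Lambda=\Z^d$ is dense.

Let $L=(\Z^d)^*$ with the Euclidean structure from Lemma~\ref{lem:X} and the norm $u\mapsto\width_u(X)$. After normalizing both norms, Theorem~\ref{thm:iso} yields $A\in\GL(d,\Z)$ with
\[
\max_{x\in B}\|Ax\|_{K\cap-K}\le d^{\varepsilon/2}\cdot C\kappa(X)(\log d)^3\cdot\frac{Cd(\log d)^C}{w}.
\]
For $w\ge d^{1+\varepsilon}\kappa(X)$ and large $d$ this is at most one. Then $A(X-x_0)\subseteq K$ for any $x_0\in X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Apply Lemma~\ref{lem:X} and \eqref{eq:kappamu} to $K^\circ$ in the dual space. This gives a Euclidean structure for which $\Z^d$ is dense and $\E\|g\|_K\le C\mu(K)(\log d)^3$. Now conclude as in the previous proof, using $\kappa(X)\le C\mu^*(X)$.
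\end{proof}

\section{Proof of Theorem~\ref{thm:iso}}
\label{sec:proofiso}

The isomorphism will be a discrete Gaussian matrix $A$ of bounded corank plus a correction of bounded rank. The image of $A$ has a very large determinant. We add short vectors to it, one at a time, each exponentially close to the current span, until the determinant is small enough to complete a basis by rounding. Such vectors exist because $A^{\mathsf T}$ takes its values in a lattice whose sublattices of small rank all have large determinant.

By (S3) we may assume that $L$ and $\Lambda$ are stable. We denote both given norms by $\|\cdot\|$. It suffices to prove the bound $d^{C\varepsilon}$ for small fixed $\varepsilon>0$. Put
\[
Q\coloneqq d^{\varepsilon^2d},\qquad s\coloneqq d^\varepsilon,\qquad j_0\coloneqq\lceil3/\varepsilon^2\rceil,
\]
and fix $k_0\ge8/\varepsilon^2$ with $\sum_{j_0<j\le k_0}1/j\ge2/\varepsilon^2$. Throughout, $d$ is large in terms of $\varepsilon$.

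\subsection{A generic sublattice}

\begin{lem}
\label{lem:generic}
There are $1\le a\le d^{C\varepsilon}$ and a primitive $a$-dense sublattice $L'\subseteq L$ of corank $k\in[k_0,3k_0/\varepsilon]$ such that every sublattice of $L'$ of rank $r\le\varepsilon d$ has determinant at least $d^{r/2}$.
\end{lem}
\begin{proof}
Take a prime $p\in[d^{C_0\varepsilon d},2d^{C_0\varepsilon d}]$, with $C_0$ a large absolute constant. Choose $\xi\in p^{-1}L^*/L^*$ uniformly at random, and let $L_p\subseteq L$ be dual to $L^*+\Z\xi$. For $a_0=2\ell p^{1/d}$, Lemma~\ref{lem:gauss} and its proof give
\[
\E\rho_{1/a_0}(L_p^*)\le\rho_{1/a_0}(L^*)+p^{1-d}\rho_{p/a_0}(L^*)\le2+2p/a_0^d\le3 .
\]
So $\rho_{1/a_0}(L_p^*)\le9$ with probability at least $\frac23$. In that case $L_p$ is $a_1$-dense for $a_1=9a_0$, by the lower bound of Lemma~\ref{lem:gauss}(2) applied to the sublattices of $L_p^*$.

Suppose that $L_p$ has a sublattice $Z$ of rank $r\le\varepsilon d$ with $\sigma=(\det Z)^{1/r}<\sqrt d$. Choose one with minimal $\sigma$. It is $\sigma$-stable and primitive in $L_p$. It is also primitive in $L$, because $\det Z<p$. A given primitive sublattice of rank $r$ lies in $L_p$ with probability $p^{-r}$. By Lemma~\ref{lem:count}(2), such a $Z$ exists with probability at most $\sum_{r\le\varepsilon d}d^{Cr^2}\ell^{Crd}p^{-r}=o(1)$. Fix $\xi\ne0$ for which there is no such $Z$ and $L_p$ is $a_1$-dense.

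By Lemma~\ref{lem:gauss}(4), $L_p^*$ contains $k_0$ independent vectors of length at most $d$, one of which represents $\xi$. Their common kernel $L''$ in $L$ is primitive and lies in $L_p$, and $\det(L_p/L'')\ge d^{-k_0}$. Put $a=a_1d^\varepsilon$ and $L'=L''_{\le a}$. If $r$ is the rank of $L''/L'$, then
\[
a^r\le\det(L''/L')=\frac{\det(L_p/L')}{\det(L_p/L'')}\le a_1^{r+k_0}d^{k_0}.
\]
Since $a_1\le d$, this gives $r\le2k_0/\varepsilon$.
\end{proof}

Divide the norm of $L'$ by $a$ and enlarge it as in (S3). This turns $L'$ into a stable lattice $G$ of rank $n=d-k$, on which $\|\cdot\|$ has Gaussian mean at most $a$. Moreover,
\begin{equation}
\label{eq:generic}
\det Z\ge(\sqrt d/a)^{\rk Z}\qquad\text{for all sublattices }Z\subseteq G\text{ with }\rk Z\le\varepsilon d .
\end{equation}

\subsection{A random matrix}

For a primitive sublattice $V\subseteq\Lambda$, let $V^\perp\subseteq\Lambda^*$ be its annihilator. Then $\det V^\perp=\det V$. Define $R_0$ by $R_0^k=(s\sqrt d)^dQ^{-1/2}$, so that $R_0\le d^{d/k}\le Q^{1/8}$.

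\begin{lem}
\label{lem:matrix}
There is an injective homomorphism $A\colon G^*\to\Lambda$ with $\|A\|_\otimes\le Cas$ and Euclidean operator norm at most $Cs\sqrt d$, whose image $V_0$ is primitive and satisfies
\[
\lambda_1(V_0^\perp)\ge R_0,\qquad \det V_0\le Q^{3/5}R_0^k\le d^d .
\]
\end{lem}
\begin{proof}
Let $A$ have distribution $D_{G\otimes\Lambda,s}$, and put $\theta=\ell/s$. By Lemma~\ref{lem:gauss}(3) and Chevet's inequality, both norm bounds hold with probability at least $0.9$.

We first bound the probability that $A$ fails to be injective modulo some prime $p\le Q$. Apply Lemma~\ref{lem:smallball} to all non-zero $x\in G^*/pG^*$. Only sublattices $Y$ with $\det Y\le p$ matter, and one of rank $r$ accounts for at most $p^r$ classes $x$. Lemma~\ref{lem:count}(1) and dyadic summation give $\sum_Y(\det Y)^{-d}\le\ell^{Crd}$ in rank $r$. So the probability is at most
\[
\sum_{p\le Q}\Bigl(2p^{n-d}+2\sum_{r\ge1}p^r\theta^{rd}\ell^{Crd}\Bigr)\le2\sum_pp^{-k}+o(1)<0.1 .
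\]

Next we bound the probability that $A^{\mathsf T}w=0$ for some primitive $w\in\Lambda^*$ with $|w|\le R_0$. Apply the last claim of Lemma~\ref{lem:smallball} to $A^{\mathsf T}$. A sublattice $Y\subseteq\Lambda^*$ of rank $r$ contains at most $(3R_0)^r$ such vectors, as $\lambda_1(\Lambda^*)\ge1$. Lemma~\ref{lem:count}(1) gives
\[
\sum_{\rk Y=r,\ \det Y\le R_0}(\det Y)^{-n}\le\ell^{Crd}R_0^kd^{-d/2}=\ell^{Crd}s^dQ^{-1/2}.
\]
Since $3R_0\ell^{Cd}s^k\le Q^{1/4}$, the probability is at most
\[
2\sum_{r\ge1}(3R_0)^r\theta^{rn}\ell^{Crd}s^dQ^{-1/2}\le2\sum_{r\ge1}Q^{r/4-1/2}s^{-(r-1)d}=o(1).
\]

Fix $A$ that satisfies the norm bounds and avoids both events. It is injective, and the saturation $V_0$ of its image has $\lambda_1(V_0^\perp)\ge R_0$. Thus $\det V_0\ge(R_0/\sqrt k)^k$, whereas
\[
\det(AG^*)\le(Cs\sqrt d)^d\le Q^{3/5}R_0^k.
\]
So the index of $AG^*$ in $V_0$ is at most $Q$. No prime $p\le Q$ divides this index, and hence it is one.
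\end{proof}

\subsection{Reducing the determinant}

Call a primitive sublattice $V\subseteq\Lambda$ \emph{admissible} if $V\supseteq V_0$ and $V/V_0$ is dense. Let $j$ be its corank and $W$ the real span of $V^\perp$. For $T\ge1$, the \emph{$T$-norm} is the Euclidean norm on $\Lambda_\R$ obtained by stretching $W$ by the factor $T$. Put $b\coloneqq Cas\,d^{10\varepsilon}\le d^{C\varepsilon}$.

\begin{lem}
\label{lem:dense}
Let $V$ be admissible.
\begin{enumerate}
\item If $\det V\le Q^{10}$, then $V$ is $b$-dense.
\item Let $M\subseteq W$ be a lattice containing $V^\perp$ with index $q$. Suppose that $\lambda_1(M)\ge\sqrt j\,T$ and $qT^j\le Q^{10}$. If $y$ has distribution $D_{\Lambda,\ell b}$ with respect to the $T$-norm, then
\[
\PP\bigl(\langle y,M\rangle\subseteq\Z\bigr)\le2/q .
\]
\end{enumerate}
\end{lem}
\begin{proof}
The map $A^{\mathsf T}$ induces an isomorphism $V_0^*\to G$ of operator norm at most $Cs\sqrt d$. By \eqref{eq:generic}, sublattices of $V_0^*$ of rank $r\le\varepsilon d$ have determinant at least $b^{-r}$. The kernel $(V/V_0)^*$ of $V^*\to V_0^*$ is sparse. So by (S1), the same bound holds for sublattices of $V^*$ of rank $r\le\varepsilon d$. For $r>\varepsilon d$ we will use $Q^{-10}\ge b^{-r}$.

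(1) The preimage in $\Lambda^*$ of a sublattice of $V^*=\Lambda^*/V^\perp$ has determinant at least one. So the sublattice itself has determinant at least $1/\det V\ge Q^{-10}$. This settles the ranks $r>\varepsilon d$, and $V^*$ is $b^{-1}$-sparse.

(2) Consider $\Gamma=\Lambda^*+M$ with the dual of the $T$-norm. Its sublattice $M$ is sparse by Minkowski's theorem, and $\Gamma/M=V^*$. By (S1), sublattices of $\Gamma$ of rank $r\le\varepsilon d$ have determinant at least $b^{-r}$. Since $\Lambda^*$ is sparse in the original norm, every sublattice of $\Gamma$ has determinant at least $q^{-1}T^{-j}\ge Q^{-10}$. So $\Gamma^*$ is $b$-dense in the $T$-norm. It has index $q$ in $\Lambda$, and Lemma~\ref{lem:gauss}(2) gives $\rho_{\ell b}(\Gamma^*)/\rho_{\ell b}(\Lambda)\le2/q$.
\end{proof}

\begin{lem}
\label{lem:descent}
There is an admissible $V$ with $\det V\le Q^9$ such that $V/V_0$ has a basis represented by vectors $y\in\Lambda$ with $\|y\|\le C\ell b$.
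\end{lem}
\begin{proof}
We maintain an admissible $V$ of corank $j$ with such a basis, and a number $R\le\lambda_1(V^\perp)$. We start with $(V_0,R_0)$. While $j>j_0$ and $R^j\ge Q^8$, we put $T=Q^{1/j}$ and pass to $V'=V+\Z y$ of corank $j-1$, and to $R'$, where
\begin{equation}
\label{eq:step}
\det V'\le\frac dT\det V,\qquad (R')^j=\frac{R^{j+1}}{Td}.
\end{equation}

Let us first draw the consequences of \eqref{eq:step}. Minkowski's theorem gives $R\le\sqrt j\,d^{d/j}\le Q$. Moreover $R\le R'\le R^{1+1/j}$, so each step multiplies the ratio $\det V/R^j$ by at most $d^2R^{1/j}\le2d^{2+d/j^2}$. Hence at all times, including after the current step,
\begin{equation}
\label{eq:ratio}
\det V/R^j\le Q^{3/5}(2d^2)^kd^{d/j_0}\le Q .
\end{equation}
We cannot reach $j=j_0$, since then $\det V\le d^{d+k}Q^{-2/\varepsilon^2}<1$ by the choice of $k_0$, while $\Lambda$ is sparse. So the process stops with $R^j<Q^8$, and then $\det V\le Q^9$.

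It remains to find $y$. Let $y$ have distribution $D_{\Lambda,\ell b}$ with respect to the $T$-norm, and let $y_W$ be its orthogonal projection to $W$. We impose three conditions.

\emph{(i) The vector is short and close to the span of $V$.} By Lemma~\ref{lem:gauss}(3), with probability at least $0.9$ we have $\|y\|\le C\ell b$ and $|y_W|\le C\ell b\sqrt j/T\le d/T\le1$.

\emph{(ii) No non-zero $w\in V^\perp$ with $|w|\le R'$ is orthogonal to $y$.} It suffices to consider primitive $w$, and there are at most $(3R'/R)^j$ of them. Put $q=\lfloor R/(\sqrt j\,T)\rfloor$ and $M=V^\perp+\Z w/q$, so that $\lambda_1(M)\ge R/q\ge\sqrt j\,T$. Lemma~\ref{lem:dense}(2) gives
\[
\PP(\langle w,y\rangle=0)\le2/q\le4\sqrt j\,T/R.
\]
So (ii) fails with probability at most $4\cdot3^j\sqrt j/d=o(1)$.

\emph{(iii) The class of $y$ in $\Lambda/V$ is not divisible by any prime $p\le Q^2$.} We claim that there is a lattice $V^\perp\subseteq M\subseteq p^{-1}V^\perp$ of index $p^3$ over $V^\perp$ with $\lambda_1(M)\ge t\coloneqq\sqrt j\,T$. If $pt\le R$, any such lattice works. Otherwise $p^{-1}V^\perp$ has at most $(3pt/R)^j$ non-zero vectors shorter than $t$. None of them lies in $V^\perp$, so each lies in a uniformly random $M$ with probability at most $p^{3-j}$. The claim follows from
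\[
p^3(3t/R)^j\le Q^6(3\sqrt j)^jQ/Q^8<1 .
\]
If $p$ divides the class of $y$, then $\langle y,M\rangle\subseteq\Z$. By Lemma~\ref{lem:dense}(2), (iii) fails with probability at most $\sum_p2p^{-3}<\frac12$.

So some $y$ satisfies (i)--(iii). By (iii) we have $y\notin V$, and (i) gives the first part of \eqref{eq:step}. By (ii), the annihilator of $V'$ has $\lambda_1\ge R'$. Hence the saturation of $V'$ has determinant at least $(R'/\sqrt j)^{j-1}$. By \eqref{eq:ratio}, the index of $V'$ in its saturation is at most $Qj^{j/2}\le Q^2$. This index divides the class of $y$, so it is one by (iii). Finally, $V'/V_0$ is dense by (S1), since $|y_W|\le1$. Thus $V'$ is admissible.
\end{proof}

\subsection{Completing the matrix}

Let $V$ be as in Lemma~\ref{lem:descent}. It is $b$-dense by Lemma~\ref{lem:dense}(1). The quotient $\Lambda/V$ is dense of rank at most $k$. By Lemma~\ref{lem:gauss}(4), it has a basis of vectors of length $O_\varepsilon(\ell)$. By the same lemma for $V$, these lift to vectors of $\Lambda$ with $\|\cdot\|\le O_\varepsilon(\ell b)$. Together with Lemma~\ref{lem:descent} we obtain
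\[
\Lambda=V_0\oplus\Z y_1\oplus\dots\oplus\Z y_k,\qquad\|y_i\|\le O_\varepsilon(\ell b).
\]
In the same way, since $L'$ is $a$-dense,
\[
L=L'\oplus\Z u_1\oplus\dots\oplus\Z u_k,\qquad\|u_i\|\le O_\varepsilon(\ell a).
\]
The tensor $A\in L'\otimes V_0$ is an isomorphism $(L')^*\to V_0$. With respect to the two decompositions,
\[
A+\sum_{i=1}^ku_i\otimes y_i\in L\otimes\Lambda
\]
is block diagonal with unimodular blocks, and so it is an isomorphism $L^*\to\Lambda$. Its norm is at most $Cas+O_\varepsilon(\ell^2ab)\le d^{C\varepsilon}$. \hfill$\qed$

\end{document}
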